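# The Berry–Esseen theorem for Euclidean minimal spanning trees

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the standardized length of the minimal spanning tree on $n$ random points in a cube is within $O(n^{-1/2})$ of the Gaussian law, in total variation and in Wasserstein distance, in every dimension $d\ge2$. The result holds for binomial and Poisson samples and for all power-weighted lengths, and its order cannot be improved. The previous rates, for Poisson samples, were an unspecified power for $d=2$ and a power of the logarithm for $d\ge3$. We also prove a Berry–Esseen bound for independent edge weights on arbitrary finite graphs. The proofs use no decay estimate for critical percolation.

## 1. Introduction

Let $Q=[0,1]^d$ with $d\ge2$. Let $\mu$ be a probability measure on $Q$ with density $f$ satisfying $0<f_-\le f\le f_+<\infty$. Fix $\alpha>0$ and put $\gamma=\alpha/d$. For a finite configuration $\omega\subset Q$, set
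$$L(\omega)=\min\Big\{\sum_{e\in T}|e|^\alpha:\ T\text{ a spanning tree on }\omega\Big\},\qquad L(\emptyset)=0.$$
Let $X_1,X_2,\dots$ be independent with law $\mu$. Write $\mathcal X_I=\{X_i:i\in I\}$, $\mathcal X_n=\{X_1,\dots,X_n\}$ and $L_n=L(\mathcal X_n)$. Let $N_t$ be an independent Poisson variable with mean $t$.

We write $\widehat Y=(Y-EY)/\sqrt{\operatorname{Var}Y}$, and $Z$ denotes an independent standard Gaussian. The total variation, Kolmogorov and 1-Wasserstein distances are $d_{TV}$, $d_K$ and $d_W$. Recall that $d_K\le d_{TV}$.

### Previous results

Lachièze-Rey and Peccati [LP1] proved the rate $t^{-1/2}$ for subgraph counts and other $U$-statistics of random geometric graphs. Second-order Poincaré inequalities [LPS, TY] give this rate for general functionals whose interactions decay fast enough. The minimal spanning tree is the basic example outside that theory. Its length is an integral, over the connection radius, of the number of components of the random geometric graph, and the integral passes through the percolation threshold.

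The central limit theorem is due to Kesten and Lee [KL] for uniform points, every $d\ge 2$ and every $\alpha>0$, and to Alexander [Al] for planar Poisson points. Lee [Le] treated non-uniform points. Kesten and Lee asked for a rate. The best bounds I know are those of Chatterjee and Sen [CS], for $f\equiv1$ and $\alpha=1$:
$$(d_K+d_W)(\widehat{L_{N_t}},Z)\le\begin{cases}Ct^{-\xi}&\text{for some }\xi>0,\text{ if }d=2,\\ C_p(\log t)^{-d/(4p)}&\text{for every }p>1,\text{ if }d\ge3.\end{cases}$$
They remark that "the question of optimal error bounds is probably very difficult". Bounds of this type were extended to vectors by Lachièze-Rey, Peccati and Yang [LPY], and recovered in [SBP]. I know of no previous rate for a fixed number of points, or in total variation.

### New results

**Theorem 1.** There are positive constants $c,C,n_0$, depending only on $d,\alpha,f_\pm$, such that for $n\ge n_0$,
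$$cn^{1-2\gamma}\le\operatorname{Var}L_n\le Cn^{1-2\gamma},\qquad d_{TV}(\widehat{L_n},Z)+d_W(\widehat{L_n},Z)\le\frac C{\sqrt n}.$$
The same bounds hold for $L_{N_t}$, with $n$ replaced by any real $t\ge n_0$.

The order in Theorem 1 cannot be improved, even for the ordinary length and uniform points.

**Theorem 2.** If $f\equiv1$ and $\alpha=1$, then for every $d\ge2$,
$$\limsup_{n\to\infty}\sqrt n\,d_K(\widehat{L_n},Z)+\limsup_{t\to\infty}\sqrt t\,d_K(\widehat{L_{N_t}},Z)>0.$$

Theorem 2 does not assert that each of the two terms is positive.

**Theorem 3.** Give the $n$ edges of a finite connected simple graph the weights $\varphi(X_1),\dots,\varphi(X_n)$. Here the $X_i$ are independent and uniform on $[0,1]$, and $\varphi\ge0$ is nondecreasing and $\lambda$-Lipschitz. If the weight $F$ of the minimal spanning tree has variance $\sigma^2>0$, then
$$d_K(\widehat F,Z)+d_W(\widehat F,Z)\le C\lambda^3n/\sigma^3$$
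with a universal constant $C$.

For cubes in $\mathbb Z^d$ and nonconstant $\varphi$, one has $\sigma^2\asymp n$ by [CS, Theorem 2.6]. The rate is therefore $n^{-1/2}$. For these weights, [CS, Theorem 2.4] gives the exponent $1/(6d)$, up to subpolynomial factors. That theorem also covers weight distributions not treated here.

### Method

Earlier proofs bound the interaction between two distant points by a two-arm probability near criticality. We avoid this in two steps.

First, we show that Wasserstein approximation needs only a sum of weighted *first* absolute moments of second differences. This refines Chatterjee's method [Ch] by integrating by parts twice, as is done on Wiener space in [NP].

Second, we bound this sum without locating its terms in space. Second differences of $L$ are controlled by the effect of a new point on the radius at which two given points become connected. That radius is 2-Lipschitz for the supremum norm, so its gradient has $\ell^1$ norm at most 2. Lemma 5 compares inserting a point with moving points. It is in the spirit of the comparisons of pivotal probabilities in [AG].

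For total variation we isolate independent local contributions, as Avram and Bertsimas [AB] did for variance lower bounds. See [CX] for total variation bounds under exponential stabilization.

### Standard facts

In Sections 2–7, constants $c,C>0$ depend only on $d,\alpha,f_\pm$. Besides the Efron–Stein inequality, we use the following.

**(F1)** [CGS, Lemma 2.4] If $Y$ is centred with variance $\sigma^2>0$, then
$$d_W(Y,\sigma Z)\le2\sigma^{-2}\sup_g|E[Yg(Y)]-\sigma^2Eg'(Y)|,$$
where $g'$ is bounded and 1-Lipschitz.

**(F2)** If $Z$ is independent of $A,A'$, then $d_{TV}(A+sZ,A'+sZ)\le d_W(A,A')/s$. For constants $a,a'$, $\sigma>0$ and $\sigma'\ge0$,
$$d_{TV}(a+\sigma Z,a'+\sigma'Z)\le C(|a-a'|+|\sigma-\sigma'|)/\sigma.$$

**(F3)** [SM] The standardized sum of $k$ independent copies of a bounded variable with a density is within $O(k^{-1/2})$ of $Z$ in total variation.

**(F4)** [Bo] A sum $\sum\xi_i$ of independent centred variables with total variance 1 can be coupled with a standard Gaussian $Z'$ so that $\|\sum\xi_i-Z'\|_4\le C(\sum E\xi_i^6)^{1/4}$. Splitting $N_t$ into $\lceil t\rceil$ identically distributed summands gives a coupling with $\|N_t-t-\sqrt tZ'\|_4\le C$ for $t\ge1$.

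## 2. Normal approximation from first moments of second differences

In this section $X=(X_1,\dots,X_n)$ is any vector with independent coordinates, $X'$ is an independent copy, and $\mathcal F_i=\sigma(X_1,\dots,X_i)$. For a function $V$ of $(X,X')$, let $V^j$ be obtained by exchanging $X_j$ and $X_j'$, and put $\Delta_jV=V-V^j$. For bounded $F=F(X)$ define
$$\beta_i=\beta_i(F)=E\big[|\Delta_iF|\,\big|\,\mathcal F_i\big],\qquad \Gamma(F)=\sum_iE|\Delta_iF|^3+\sum_{i\ne j}E\big[\beta_i^2|\Delta_i\Delta_jF|\big].$$

**Proposition 4.** Let $\sigma^2=\operatorname{Var}F$ and $s\ge0$, with $\sigma^2+s^2>0$. Then
$$d_W\big(F+sZ,\ EF+\sqrt{\sigma^2+s^2}\,Z\big)\le\frac{4\Gamma(F)}{\sigma^2+s^2}.$$

*Proof.* Assume $EF=0$ and take $g$ as in (F1). The martingale differences of $F$ and of $g'(F)$ are
$$\xi_i=E[\Delta_iF\mid\mathcal F_i],\qquad\zeta_i=E[\Delta_i(g'(F))\mid\mathcal F_i].$$
Both are bounded in absolute value by $\beta_i$. Both are orthogonal to every variable that does not depend on $X_i$. In particular, $E[Fg(F)]=\sum_iE[\xi_i\Delta_i(g(F))]$.

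Put $T_i=\xi_i\Delta_iF$, so that $\sum_iET_i=\sigma^2$. Taylor's formula and Hölder's inequality give
$$\Big|E[Fg(F)]-\sum_iE[T_ig'(F)]\Big|\le\frac12\sum_iE|\Delta_iF|^3.$$
Moreover,
$$\sum_iE[T_ig'(F)]-\sigma^2Eg'(F)=\sum_{i,j}E[T_i\zeta_j].$$
A diagonal term has absolute value at most $E|\Delta_iF|^3$. For $j\ne i$, the variable $T_i^j$ does not depend on $X_j$. Hence
$$E[T_i\zeta_j]=E[\zeta_j\Delta_jT_i]=E[\zeta_j\,\xi_i^j\,\Delta_j\Delta_iF]+E[\zeta_j\,(\Delta_j\xi_i)\,\Delta_iF].$$

Each of these two terms has absolute value at most $\frac12E[(\beta_i^2+\beta_j^2)|\Delta_i\Delta_jF|]$. For the first, use $|\zeta_j\xi_i^j|\le\frac12(\beta_j^2+(\beta_i^j)^2)$ and the invariance of $|\Delta_i\Delta_jF|$ under the $j$th exchange.

The second term vanishes if $j>i$. If $j<i$, condition on $\mathcal F_i$ and $X_j'$. The conditional mean of $|\Delta_iF|$ is $\beta_i$, and that of $\Delta_j\Delta_iF$ is $\Delta_j\xi_i$. The term is therefore bounded by
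$$E[\beta_j\beta_i|\Delta_j\xi_i|]\le E[\beta_j\beta_i|\Delta_i\Delta_jF|].$$

Summing gives
$$|E[Fg(F)]-\sigma^2Eg'(F)|\le2\Gamma(F).\tag{1}$$
Finally, let $Y=F+sZ$ and $\bar g(x)=Eg(x+sZ)$. Gaussian integration by parts gives
$$E[Yg(Y)]-(\sigma^2+s^2)Eg'(Y)=E[F\bar g(F)]-\sigma^2E\bar g'(F).$$
Apply (1) to $\bar g$ and use (F1). ∎

## 3. The effect of a new point on a connection radius

Let $G_r(\omega)$ be the graph joining points of $\omega$ at distance at most $r$. Write $\omega+x$ for $\omega$ with $x$ added, and $B(x,r)$ for the closed ball.

For $z\in Q$ and $0<u\le\sqrt d$, let $h_{z,u}(\omega)$ be the indicator that some point of $Q\cap B(z,2u)$ is at distance greater than $u/3$ from $\omega$. It has three properties.

* **(H1)** It is nonincreasing in $\omega$ and depends only on $\omega\cap B(z,3u)$.
* **(H2)** If $h_{z,u}(\omega)=0$, then $\omega$ meets $B(z,u)$, and any $a,b\in Q\cap B(z,2u)$ are connected in $G_u(\omega+a+b)$.
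* **(H3)** $Eh_{z,u}(\mathcal X_m)\le Ce^{-cmu^d}$ for $m\ge0$.

For (H2), follow the segment $[a,b]$ in steps of length at most $u/3$, choosing a point of $\omega$ within $u/3$ at each step. For (H3), cover $Q\cap B(z,2u)$ by at most $C$ balls of radius $u/6$ centred in $Q$. Each has $\mu$-measure at least $cu^d$, and $h_{z,u}=1$ forces one of them to be empty.

Fix distinct $a,b\in Q$ and put $\ell=|a-b|$. Define
$$\tau(\omega)=\tau_{ab}(\omega)=\min\{r\ge\ell/2:\ a\text{ and }b\text{ are connected in }G_r(\omega+a+b)\}.$$
Then $\tau\in[\ell/2,\ell]$, and $\tau$ is nonincreasing in $\omega$. By (H2), $\tau(\omega)=\ell/2$ whenever $h_{a,\ell/2}(\omega)=0$.

Moving every point of $\omega=\{x_1,\dots,x_m\}$ by at most $\varepsilon$ changes $\tau$ by at most $2\varepsilon$. Thus $\tau$ is differentiable almost everywhere on $Q^m$, and $\sum_i|\nabla_{x_i}\tau|\le2$. The gradient vanishes wherever $\tau$ is differentiable and takes its minimum value $\ell/2$. Consequently,
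$$\sum_i|\nabla_{x_i}\tau(\omega)|\le2h_{a,\ell/2}(\omega)\quad\text{almost everywhere.}\tag{2}$$

The next lemma bounds the effect of an insertion by this gradient. It is uniform in the configuration outside a cube.

**Lemma 5.** Let $\Lambda\subset Q$ be a cube with side in $[4\ell,8\ell]$, containing neither $a$ nor $b$. Let $\omega$ be a finite configuration outside $\Lambda$, and let $Y_1,Y_2,\dots$ be independent with law $\mu(\cdot\mid\Lambda)$. Put
$$\tau_k=\tau(\omega+Y_1+\dots+Y_k),\qquad s_k=E\sum_{i\le k}|\nabla_{Y_i}\tau_k|.$$
With $k_0=4\lceil16\sqrt d\rceil^d$, for every $k\ge0$,
$$E\tau_k-E\tau_{k+1}\le C\ell\big(s_k+\mathbf 1_{\{k<k_0\}}s_{k+1}\big).$$

*Proof.* For $r\in[\ell/2,\ell]$ let $p_k=p_k(r)=P(\tau_k\le r)$. The left side equals $\int_{\ell/2}^\ell(p_{k+1}-p_k)\,dr$.

The $L^1$ Poincaré inequality on a cube and the bounds on $f$ give
$$E|g(Y_1)-g(Y_2)|\le C\ell\,E|\nabla g(Y_1)|$$
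for Lipschitz $g$. Replace $Y_1,\dots,Y_k$ by independent copies one at a time, and call the resulting radius $\tau_k'$. We obtain
$$\int_{\ell/2}^\ell p_k(1-p_k)\,dr=\tfrac12E|\tau_k-\tau_k'|\le C\ell s_k,\tag{3}$$
with $C$ independent of $k$.

*Case $k\ge k_0$.* Suppose $\tau_{k+1}\le r$, and choose a path from $a$ to $b$ at radius $r$ with the fewest vertices. Nonconsecutive vertices are more than $r\ge\ell/2$ apart. Divide $\Lambda$ into $k_0/4$ cubes of diameter at most $\ell/2$. Each contains at most two vertices of the path, so the path uses at most $k_0/2$ of the $Y_i$.

Deleting a uniformly chosen one of $Y_1,\dots,Y_{k+1}$ therefore preserves the connection with probability at least $1/2$. Thus $p_k\ge p_{k+1}/2$, and
$$p_{k+1}-p_k\le\min(p_k,1-p_k)\le2p_k(1-p_k).$$
Now apply (3).

*Case $k<k_0$.* If $\tau_0\le r$, then $p_{k+1}-p_k=0$. Otherwise consider the concentric subcube of $\Lambda$ with side $\ell$. Its conditional measure is at least $c_0=8^{-d}f_-/f_+$, and its distance from the complement of $\Lambda$ exceeds $r$. If $Y_1,\dots,Y_{k+1}$ all fall in it, then $a$ and $b$ remain disconnected. Hence $1-p_{k+1}\ge c_0^{k_0}$, and
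$$p_{k+1}-p_k\le c_0^{-k_0}p_{k+1}(1-p_{k+1}).$$
Apply (3) with $k+1$ in place of $k$. ∎

We now sum Lemma 5 over cubes. To accommodate the factor $\beta_i^2$ in $\Gamma$, we include a weight. Define
$$R(z,\omega)=\int_0^{\sqrt d}h_{z,u}(\omega)\,d(u^{2\alpha}).$$
This is nonincreasing in $\omega$. By (H3) and Minkowski's inequality,
$$\|R(z,\mathcal X_m)\|_p\le C_pm^{-2\gamma},\qquad p\ge1.\tag{4}$$

**Proposition 6.** Let $m\ge1$, let $z\in Q$, and let $I\subset\{1,\dots,m\}$ satisfy $m/4\le|I|\le3m/4$. Then
$$E\Big[\big(m^{-2\gamma}+R(z,\mathcal X_I)\big)\big(\tau(\mathcal X_m)-\tau(\mathcal X_{m+1})\big)\Big]\le Cm^{-1-2\gamma}\,\ell\,e^{-cm\ell^d}.$$

*Proof.* Write $A=\tau(\mathcal X_m)-\tau(\mathcal X_{m+1})$, $h=h_{z,u}(\mathcal X_I)$ and $h'=h_{a,\ell/2}(\mathcal X_m)$. Assuming only $|I|\le3m/4$, we first prove
$$E[hA]\le C\ell(\ell^d+u^d+m^{-1})E[hh'].\tag{5}$$
We always have $0\le A\le\ell h'$. This proves (5) when $\ell>1/4$.

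If $\ell\le1/4$, partition $Q$ into congruent cubes with side in $[4\ell,8\ell]$. The cubes meeting $\{a,b\}\cup B(z,3u)$ have total measure at most $C(\ell^d+u^d)$. The event that $X_{m+1}$ falls in one of them contributes at most $C\ell(\ell^d+u^d)E[hh']$.

For any other cube $\Lambda$, put $S_\Lambda(\omega)=\sum_{x\in\omega\cap\Lambda}|\nabla_x\tau(\omega)|$. Condition on which of $X_1,\dots,X_m$ lie in $\Lambda$ and on the positions of the others. This determines $h$, by (H1). Lemma 5 gives
$$E[hA\mathbf 1_{\{X_{m+1}\in\Lambda\}}]\le C\ell\,\mu(\Lambda)E[hS_\Lambda(\mathcal X_m)]+C\ell\,E[\mathbf 1_{\{X_{m+1}\in\Lambda\}}\Phi_\Lambda],$$
where
$$\Phi_\Lambda=h\,S_\Lambda(\mathcal X_{m+1})\,\mathbf 1_{\{|\mathcal X_{m+1}\cap\Lambda|\le k_0\}}.$$

The variable $\Phi_\Lambda$ is symmetric in the points with indices outside $I$. There are at least $m/4$ such points, and at most $k_0$ of them lie in $\Lambda$ when $\Phi_\Lambda\ne0$. Therefore
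$$E[\mathbf 1_{\{X_{m+1}\in\Lambda\}}\Phi_\Lambda]\le\frac{4k_0}mE[hS_\Lambda(\mathcal X_{m+1})].$$
By (2) and (H1), both $\sum_\Lambda S_\Lambda(\mathcal X_m)$ and $\sum_\Lambda S_\Lambda(\mathcal X_{m+1})$ are at most $2h'$. Since $\mu(\Lambda)\le C\ell^d$, summing over $\Lambda$ proves (5).

Cauchy–Schwarz and (H3) now yield, after decreasing $c$,
$$E[hA]\le\frac{C\ell}m\,e^{-cm\ell^d}(1+mu^d)e^{-c|I|u^d}.$$
Taking $I=\emptyset$, so that $h=1$, and letting $u\downarrow0$ gives $EA\le C\ell m^{-1}e^{-cm\ell^d}$. For $|I|\ge m/4$, integrating against $d(u^{2\alpha})$ gives the required bound on $E[R(z,\mathcal X_I)A]$. ∎

## 4. Differences of the spanning tree length

Write $D_xL(\omega)=L(\omega+x)-L(\omega)$. For nonempty $\omega$, let $\kappa_r(\omega)$ be the number of components of $G_r(\omega)$. By Kruskal's algorithm, a minimal spanning tree has exactly $\kappa_r(\omega)-1$ edges longer than $r$. Thus
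$$L(\omega)=\int_0^{\sqrt d}(\kappa_r(\omega)-1)\,d(r^\alpha),\qquad D_xL(\omega)=\int_0^{\sqrt d}(1-J_r(x,\omega))\,d(r^\alpha),\tag{6}$$
where $J_r(x,\omega)$ counts the components of $G_r(\omega)$ having a vertex in $B(x,r)$.

Vertices in different components are more than $r$ apart, so $J_r\le3^d$. By (H2), $J_r(x,\omega)=1$ when $h_{x,r}(\omega)=0$. Since $(\int h\,d(r^\alpha))^2\le\int h\,d(r^{2\alpha})$ whenever $0\le h\le1$, we get
$$|D_xL(\omega)|^2\le9^dR(x,\omega).\tag{7}$$

**Lemma 7.** Let $m\ge24$ and $I\subset\{1,\dots,m\}$ with $m/3\le|I|\le2m/3$. Let $Y\sim\mu$ be independent of $\mathcal X_m$. For all $x,z\in Q$, with $W=m^{-2\gamma}+R(z,\mathcal X_I)$,
$$E\big[W|D_xD_YL(\mathcal X_m)|\big]\le Cm^{-1-3\gamma}.$$
In particular, $E|D_xD_YL(\mathcal X_m)|\le Cm^{-1-\gamma}$.

*Proof.* Suppose $J_r(x,\omega+y)\ne J_r(x,\omega)$. Then $h_{x,r}(\omega)=1$, because otherwise both numbers equal 1.

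If also $|x-y|>r$, some $a,b\in\omega\cap B(x,r)$ are connected in $G_r(\omega+y)$ but not in $G_r(\omega)$. For this pair,
$$|a-b|/2\le r<|a-b|,\qquad\tau_{ab}(\omega+y)\le r<\tau_{ab}(\omega).$$
It follows from (6) that
$$\begin{aligned}|D_xD_yL(\omega)|\le{}&C\int_0^{\sqrt d}\mathbf 1_{\{|x-y|\le r\}}h_{x,r}(\omega)\,d(r^\alpha)\\&+C\sum_{a\ne b\in\omega}\mathbf 1_{\{|x-a|\le|a-b|\}}|a-b|^{\alpha-1}\big(\tau_{ab}(\omega)-\tau_{ab}(\omega+y)\big).\end{aligned}$$

Take $\omega=\mathcal X_m$ and $y=Y$, multiply by $W$, and take expectations. By Cauchy–Schwarz, (4) and (H3), the first line contributes at most
$$Cm^{-2\gamma}\int_0^\infty r^de^{-cmr^d}\,d(r^\alpha)\le Cm^{-1-3\gamma}.$$

For the second line, fix the indices of $a,b$ and condition on their positions. Removing those indices from $I$ only increases $W$. Proposition 6 then applies to the other $m-2$ points. Writing $b=a+w$ and integrating first over $a$, we bound the total contribution by
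$$Cm^2\,m^{-1-2\gamma}\int_{\mathbb R^d}|w|^{d+\alpha}e^{-cm|w|^d}\,dw\le Cm^{-1-3\gamma}.\qquad∎$$

Let $n\ge30$. We have $\Delta_iL_n=D_{X_i}L(\omega)-D_{X_i'}L(\omega)$, where $\omega=\mathcal X_n\setminus\{X_i\}$. By (4) and (7),
$$\|\Delta_iL_n\|_p\le C_pn^{-\gamma}.\tag{8}$$
For distinct $i\le n$ and $j\le n+1$, put $I=\{1,\dots,\lfloor n/2\rfloor\}\setminus\{i,j\}$ and
$$W_{ij}=n^{-2\gamma}+R(X_i,\mathcal X_I)+\int R(z,\mathcal X_I)\,\mu(dz).$$
We claim that
$$EW_{ij}\le Cn^{-2\gamma},\qquad\beta_i(L_n)^2\le CW_{ij},\qquad E\big[W_{ij}|\Delta_i\Delta_jL_n|\big]\le Cn^{-1-3\gamma},\tag{9}$$
where the last assertion is for $j\le n$.

The first bound follows from (4). For the second, Jensen's inequality and (7) give
$$\beta_i(L_n)^2\le CE[R(X_i,\omega)+R(X_i',\omega)\mid\mathcal F_i].$$
If $i\le n/2$, keep in $\omega$ only the points with indices above $n/2$. These are independent of $\mathcal F_i$, so (4) applies. If $i>n/2$, keep only $\mathcal X_I$, which is $\mathcal F_i$-measurable.

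For the third bound, $\Delta_i\Delta_jL_n$ is an alternating sum of four terms $D_xD_yL(\mathcal X_n\setminus\{X_i,X_j\})$, with $x\in\{X_i,X_i'\}$ and $y\in\{X_j,X_j'\}$. Condition on $X_i,X_i'$ and apply Lemma 7. This proves (9).

From (8), (9) and the Efron–Stein inequality,
$$\Gamma(L_n)\le Cn^{1-3\gamma},\qquad\operatorname{Var}L_n\le Cn^{1-2\gamma}.\tag{10}$$

We also need regularity in the sample size. Put $a_n=EL_n$ and $v_n=\operatorname{Var}L_n$. Then
$$|a_{n+1}-a_n|\le Cn^{-\gamma},\qquad|a_{n+2}-2a_{n+1}+a_n|\le Cn^{-1-\gamma},\qquad|v_{n+1}-v_n|\le Cn^{-2\gamma}.\tag{11}$$
The first two bounds follow from (4), (7) and Lemma 7. For the third, let $A=L_{n+1}-L_n$, so that $EA^2\le Cn^{-2\gamma}$. The martingale differences $\xi_i$ of $L_n$ satisfy $|\xi_i|\le\beta_i(L_n)\le Cn^\gamma W_{i,n+1}$, by (9). Also, with $\omega=\mathcal X_n\setminus\{X_i\}$,
$$\Delta_iA=D_{X_i}D_{X_{n+1}}L(\omega)-D_{X_i'}D_{X_{n+1}}L(\omega).$$
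Lemma 7 therefore gives
$$|\operatorname{Cov}(L_n,A)|=\Big|\sum_{i\le n}E[\xi_i\Delta_iA]\Big|\le Cn\cdot n^\gamma\cdot n^{-1-3\gamma}=Cn^{-2\gamma}.$$
Since $v_{n+1}-v_n=\operatorname{Var}A+2\operatorname{Cov}(L_n,A)$, this proves (11).

## 5. Proof of Theorem 1 for a fixed sample size

Throughout this section $n$ is large. We first extract from $L_n$ a sum of conditionally independent terms.

**Good cells.** Colour each $X_i$ red with conditional probability $f_-/f(X_i)$, independently. Then $P(X_i\in dx,\ X_i\text{ red})=f_-\,dx$. Partition $Q$ into $\lceil n^{1/d}\rceil^d$ congruent cubes, called cells, of side $4\delta\asymp n^{-1/d}$. In each cell use coordinates with unit length $\delta$, in which the cell is $[-2,2]^d$.

Fix a finite subset $\mathcal N$ of the unit sphere such that every point of the sphere is within $0.1$ of $\mathcal N$. Put $p=(0.7,0,\dots,0)$. Choose $0<\varepsilon\le0.01$ so that the balls $B(q,\varepsilon)$, $q\in\mathcal N\cup\{p\}$, are disjoint. Call a cell *good* if it contains exactly the following sample points:

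* one point in each $B(q,\varepsilon)$, $q\in\mathcal N$, called the shell points;
* one point $P$ in $B(p,\varepsilon)$;
* one red point $Y$ in $B(P-p,\varepsilon)$, called the leaf.

Let $K\le n$ be the number of good cells. Put $k=|\mathcal N|+2$. Each cell is good with probability at least $\frac{n!}{(n-k)!}(c/n)^k(1-C/n)^n\ge c'$, for a constant $c'>0$. Changing one coloured point changes $K$ by at most 2. Hence
$$EK\asymp n,\qquad\operatorname{Var}K\le Cn.\tag{12}$$

**Removing a leaf decreases $L$ by exactly $\delta^\alpha|Y-P|^\alpha$.** This holds whatever the configuration outside its cell. To check it, work in cell coordinates, and let $\omega$ be the configuration without $Y$.

The nearest point to $Y$ is $P$, and $0.69\le|Y-P|\le0.71$. Thus $J_r(Y,\omega)=0$ for $r<|Y-P|$.

Now let $r\ge|Y-P|$. Since the sphere is connected, the shell points are connected at radius $0.22$. The point $P$ is within $0.42$ of a shell point. Any point $w$ outside the cell has $|w|\ge2$ and is within $|w|-0.89<|w-Y|$ of a shell point. So every point of $\omega\cap B(Y,r)$ is in the component of $P$, and $J_r(Y,\omega)=1$. The claim follows from (6).

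**A conditional decomposition.** Let $\mathcal G$ be generated by the set of good cells, the indices of their leaves, and the positions and colours of all other points. Given $\mathcal G$, the only constraint on each leaf is that it is red and lies in its ball. Red points have constant density. The vectors $Y-P$ are therefore conditionally independent and uniform on $B(-p,\varepsilon)$.

Thus the $K$ variables $\theta=|Y-P|^\alpha$ are conditionally independent, with a fixed bounded law having a density. Let $\bar\theta$ and $\eta^2>0$ be its mean and variance. Put
$$H=\delta^\alpha\sum_{\text{good cells}}(\theta-\bar\theta),\qquad G=L_n-H.$$
Removing the leaves one at a time shows that $G$ is $\mathcal G$-measurable. Consequently,
$$v_n=\operatorname{Var}G+s_0^2,\qquad s_0^2=\eta^2\delta^{2\alpha}EK\asymp n^{1-2\gamma}.\tag{13}$$
With (10), this proves the variance bounds. Proposition 4 with $s=0$ now gives
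$$d_W(\widehat{L_n},Z)\le4\Gamma(L_n)v_n^{-3/2}\le Cn^{-1/2}.$$

**Total variation.** Apply (F3) and (F2) conditionally on $\mathcal G$, and then use (12):
$$d_{TV}(L_n,G+s_0Z)\le P(K<EK/2)+\frac C{\sqrt n}+C\,\frac{E|K-EK|}{EK}\le\frac C{\sqrt n}.\tag{14}$$

Regard $G$ as a function of the independent coloured points. The variable $H$ is a sum of functions of single cells, each bounded by $Cn^{-\gamma}$. Hence $|\Delta_iH|$ and $|\Delta_i\Delta_jH|$ are at most $Cn^{-\gamma}$, and $\beta_i(G)^2\le CW_{ij}$.

Moreover, $\Delta_i\Delta_jH=0$ unless one of $X_j,X_j'$ shares a cell with one of $X_i,X_i'$. Given all variables with index other than $j$, this has probability at most $C/n$. Those variables determine $W_{ij}$. Thus (8) and (9) give $\Gamma(G)\le Cn^{1-3\gamma}$.

Write $s_0Z$ as $sZ_1+sZ_2$, with $s=s_0/\sqrt2$ and independent standard Gaussians $Z_1,Z_2$. Apply Proposition 4 to $G+sZ_1$, and then use $sZ_2$ in (F2). By (13),
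$$d_{TV}(G+s_0Z,\ a_n+\sqrt{v_n}Z)\le4\Gamma(G)/s^3\le Cn^{-1/2}.$$
Together with (14), this proves Theorem 1 for $L_n$. ∎

## 6. Proof of Theorem 1 for Poisson samples

Let $t$ be large. Write $N=N_t$, $n=\lfloor t\rfloor$, $\sigma_k=\sqrt{v_k}$ and
$$Y_t=a_N+\sigma_NZ.$$
This variable has the same mean and variance as $L_N$. Since $0\le L_k\le Ck$, the event $\{|N-t|>t/2\}$ contributes an exponentially small amount to every estimate below. Conditioning on $N$ and using Section 5,
$$d_{TV}(L_N,Y_t)\le Ct^{-1/2},\qquad d_W(L_N,Y_t)\le Ct^{-\gamma}.\tag{15}$$

Let $\rho=a_{n+1}-a_n=O(t^{-\gamma})$. For $|k-t|\le t/2$, (11) gives
$$|a_k-a_n-\rho(k-t)|\le Ct^{-\gamma}\big(1+(k-t)^2/t\big),\qquad|v_k-v_n|\le Ct^{-2\gamma}|k-n|.$$
Since $\sigma_n\asymp t^{1/2-\gamma}$, it follows that
$$\|a_N-a_n-\rho(N-t)\|_4+\|\sigma_N-\sigma_n\|_4\le Ct^{-\gamma},\qquad\|v_N-v_n\|_2\le Ct^{1/2-2\gamma}.\tag{16}$$

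Couple $N$ with $Z'$ as in (F4), independently of $Z$. The Gaussian variable
$$\widetilde Y=a_n+\rho\sqrt tZ'+\sigma_nZ$$
has standard deviation of order $t^{1/2-\gamma}$, and $\|Y_t-\widetilde Y\|_4\le Ct^{-\gamma}$. The means and standard deviations of $Y_t$ and $\widetilde Y$ therefore differ by $O(t^{-\gamma})$. This gives $\operatorname{Var}L_N\asymp t^{1-2\gamma}$. With $Z''$ the standardization of $\widetilde Y$, it also gives
$$\|\widehat{Y_t}-Z''\|_4\le Ct^{-1/2}.\tag{17}$$
The Wasserstein bound follows from (15) and (17).

Conditioning on $(N,Z')$ and using (F2) and (16) gives $d_{TV}(Y_t,\widetilde Y)\le Ct^{-1/2}$. By (F2) again, replacing the mean and variance of $\widetilde Y$ by those of $L_N$ costs $O(t^{-1/2})$. With (15), this completes the proof of Theorem 1. ∎

## 7. Proof of Theorem 2

Here $f\equiv1$ and $\gamma=1/d$. Steele [St] proved that $a_n\sim c_1n^{1-\gamma}$ with $c_1>0$. Kesten and Lee [KL] proved that $(L_n-a_n)/n^{1/2-\gamma}$ converges in law to a centred Gaussian with variance $c_2>0$. With Theorem 1, this implies $v_n\sim c_2n^{1-2\gamma}$. Therefore
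$$M(t):=Ea_{N_t}\sim c_1t^{1-\gamma},\qquad V(t):=Ev_{N_t}\sim c_2t^{1-2\gamma}.$$

Suppose both upper limits in Theorem 2 vanish. We show that this is incompatible with the skewness introduced by randomizing the sample size.

Conditioning on $N=N_t$ gives $d_K(L_N,Y_t)=o(t^{-1/2})$. Hence $d_K(\widehat{Y_t},Z)=o(t^{-1/2})$. Take a smooth compactly supported $\chi$ equal to 1 on $[-1,1]$, and write
$$x^3=x^3\chi(x/A)+g_A(x).$$
For fixed $A$, the expectations of the first term at $\widehat{Y_t}$ and at $Z$ differ by $o(t^{-1/2})$. Since $|g_A'(x)|\le C|x|^3/A$, Hölder's inequality and (17) bound the corresponding difference for $g_A$ by $Ct^{-1/2}/A$. Letting $A\to\infty$ gives $E\widehat{Y_t}^{\,3}=o(t^{-1/2})$, that is,
$$E(Y_t-M)^3=o(t^{1-3\gamma}).\tag{18}$$

We now compute this moment. Put $\bar N=N-t$. Differentiating the Poisson probabilities gives
$$E[\bar Na_N]=tM',\qquad E[\bar Nv_N]=tV',\qquad E[(\bar N^2-N)a_N]=t^2M''.$$
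Thus $a_N=M+M'\bar N+q$, where $q$ is orthogonal to $1$ and to $N$. Orthogonal projection onto the span of $1$ and $N$ is bounded on $L^4$, uniformly for $t\ge1$. So (16) gives $\|q\|_4=O(t^{-\gamma})$.

Since $\bar N^2-N$ is also orthogonal to $1$ and $N$, we have $E[\bar N^2q]=t^2M''$. In particular, $M''=O(t^{-1-\gamma})$. Hence
$$M(t+\varepsilon t)-M(t)=\varepsilon tM'(t)+O(\varepsilon^2t^{1-\gamma}).$$
Letting $t\to\infty$ and then $\varepsilon\downarrow0$ shows that $M'\sim bt^{-\gamma}$, where $b=c_1(1-\gamma)>0$.

Using $E\bar N^3=t$ and (16), we obtain
$$\begin{aligned}E(Y_t-M)^3&=E(a_N-M)^3+3\operatorname{Cov}(a_N,v_N)\\&=tM'^3+3t^2M'^2M''+3tM'V'+O(t^{1/2-3\gamma}).\end{aligned}$$
Divide by $tM'$. Then (18) says that
$$\Big(\tfrac32tM'^2+3V\Big)'-\tfrac12M'^2=o(t^{-2\gamma}).$$
Integrate over $[T,2T]$, divide by $\int_T^{2T}t^{-2\gamma}dt$, and let $T\to\infty$. The result is
$$b^2(1-3\gamma)+3c_2(1-2\gamma)=0.$$
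For $d=2$ the left side is $-b^2/2<0$. For $d\ge3$ it is positive. This contradiction proves Theorem 2. ∎

## 8. Proof of Theorem 3

Constants in this section are universal. By scaling, take $\lambda=1$.

For an edge $i$, consider the paths that join its endpoints and avoid $i$. Let $\tau_i$ be the minimum, over these paths, of the largest $X_e$ on the path. Set $\tau_i=1$ if there is no such path. By Kruskal's algorithm, $F-\varphi(X_i\wedge\tau_i)$ does not depend on $X_i$.

For $j\ne i$, let $\tau_{ij}^-$ and $\tau_{ij}^+$ be the values of $\tau_i$ when $X_j$ is set to $0$ and to $1$. Then $\tau_i$ is the median of $\tau_{ij}^-,X_j,\tau_{ij}^+$. Put $w_{ij}=\tau_{ij}^+-\tau_{ij}^-$, which depends on neither $X_i$ nor $X_j$. Since $t\mapsto\varphi(x\wedge t)-\varphi(x'\wedge t)$ is 1-Lipschitz,
$$|\Delta_iF|\le1,\qquad|\Delta_i\Delta_jF|\le w_{ij},\tag{19}$$
for all values of the replaced coordinates. We claim that
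$$E\Big(\sum_{j\ne i}w_{ij}\Big)^2\le8.\tag{20}$$

Fix $i$ and drop it from the notation. On the event $A_j=\{\tau_j^-<X_j<\tau_j^+\}$ we have $\tau=X_j$. So almost surely at most one $A_j$ occurs.

For $0\le p<1$, let $\mathcal H_p$ be generated by the set of edges with $X_e\le p$. The count $\nu(p)=\#\{j:\tau_j^-\le p<\tau\}$ is $\mathcal H_p$-measurable. An edge with $X_j\le p$ does not contribute to $\nu(q)$ for $q\ge p$. Hence
$$\int_p^1\nu(q)\,dq\le\sum_j\mathbf 1_{\{X_j>p\}}\big(\tau_j^+-(\tau_j^-\vee p)\big)_+.$$
Given $\mathcal H_p$ and all coordinates other than $j$, the variable $X_j$ is uniform on $(p,1)$ on the event $\{X_j>p\}$. The $j$th summand is therefore at most the conditional probability of $A_j$. It follows that $E[\int_p^1\nu\mid\mathcal H_p]\le1$, and
$$E\Big(\sum_j(\tau-\tau_j^-)\Big)^2=2\int_0^1E\Big[\nu(p)\int_p^1\nu(q)\,dq\Big]dp\le2E\int_0^1\nu\le2.$$
Running the levels downward from 1 gives the same bound for $\sum_j(\tau_j^+-\tau)$. This proves (20).

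By (19) and (20), $\Gamma(F)\le Cn$. Proposition 4 gives the Wasserstein bound.

For the Kolmogorov bound, let $X^A$ be $X$ with its coordinates in $A$ replaced by those of $X'$. Put
$$T_A=\frac12\sum_{j=1}^n\Delta_jF\,\big(F(X^{A\setminus\{j\}})-F(X^{A\cup\{j\}})\big).$$
Define $T_A'$ in the same way, with an absolute value on the last factor. Let $T,T'$ be their averages over the following law on $A$: choose $u$ uniformly in $[0,1]$, then include each index independently with probability $u$. By the beta integral, these are the variables of [LP2, Theorem 4.2]. When $|\Delta_jF|\le1$, that theorem gives
$$d_K(\widehat F,Z)\le\frac{\sqrt{\operatorname{Var}T}+\sqrt{\operatorname{Var}T'}}{\sigma^2}+\frac n{\sigma^3}.$$

By (19), resampling the pair $(X_i,X_i')$ changes $T_A$ or $T_A'$ by at most
$$1+\frac12\sum_{j\ne i}\big(w_{ij}(X)+w_{ij}(X^A)\big).$$
The Efron–Stein inequality and (20) bound both variances by $Cn$. By convexity, the same holds for $T$ and $T'$. Finally, Efron–Stein gives $\sigma^2\le n/2$, so $\sqrt n/\sigma^2\le n/\sigma^3$. ∎
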